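\documentclass[11pt]{article}

\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[sort]{cite}

\title{Summation of Star Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}[1]{\overline{#1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\Cinf}{C^\infty}
\newcommand{\starh}{\mathbin{\star_\hbar}}
\newcommand{\Wick}{\mathcal{W}}
\newcommand{\Soft}{\mathcal{V}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\renewcommand{\labelenumi}{\textit{\roman{enumi}.)}}
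\numberwithin{equation}{section}

\begin{document}

\maketitle

\begin{abstract}
    We prove that every formal star product on a Poisson manifold $M$
    is the asymptotic expansion of associative, continuous products on
    the whole Fr\'echet space $\Cinf(M)$, which depend holomorphically
    on $\hbar \in \mathbb{C} \setminus (-\infty, 0]$. Holomorphic
    dependence at $\hbar = 0$ is impossible unless the product is
    commutative. Hermitian star products yield $^*$-algebras with
    faithful $^*$-representations, and those of Wick type have
    coherent states on every K\"ahler manifold. A variant of the
    construction realizes every star product, to all orders, by a
    strict deformation quantization with deformed involution.
\end{abstract}

\section{Introduction}
\label{sec:Intro}

In deformation quantization, Planck's constant is treated either as a
formal variable or as a number.

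In the formal theory of \cite{BFFLS} one looks for an associative
product $f \star g = \sum_r \lambda^r C_r(f,g)$ on
$\Cinf(M)[[\lambda]]$ which deforms the pointwise product in the
direction of a Poisson bracket. Such star products exist on all
symplectic manifolds \cite{DL, Fedosov} and on all Poisson manifolds
\cite{Kontsevich}. On K\"ahler manifolds they can be chosen of Wick
type \cite{Karabegov, BW}.

In the strict theory of \cite{Rieffel89} one asks for a product, an
involution and a $C^*$-norm for each value of $\hbar$. Here the known
algebras of functions come mostly from group actions \cite{Rieffel93,
  BG}. If one only asks for quantization maps, then Berezin-Toeplitz
operators \cite{BMS} and Fedosov's asymptotic operator representations
\cite{Fedosov} are available under integrality conditions. The
constructions of \cite{NNP, Li, CT} need no integrality, but control
only the first order in $\hbar$.

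Beiser, R\"omer and Waldmann \cite{BRW} proposed to work between these
two theories and to deform $\Cinf(M)$, or a subalgebra of it, as a
\emph{Fr\'echet algebra}, see also \cite{DKMM, OMMY, PS}. They did so
for the Wick product on $\mathbb{C}^n$, with general K\"ahler
manifolds in mind. By now, Fr\'echet deformations are known for
constant and linear Poisson structures \cite{Waldmann14, ESW}, the
Poincar\'e disk \cite{BeW, KRSW}, semisimple coadjoint orbits
\cite{Schmitt}, cotangent bundles of Lie groups \cite{HRW}, certain
polynomial Poisson structures \cite{BS} and certain twists \cite{EHW}.
Each of these uses explicit formulas and a special class of analytic
functions, and there has been no general existence theorem
\cite{Waldmann19, Heins}. In particular, the most basic version of the
convergence problem described in \cite[Sect.~2]{Waldmann19} was open:
is a given star product the asymptotic expansion of products under
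which some large space of functions is an honest algebra?

We show that the answer is always yes, and that one can take
\emph{all} smooth functions. For every star product on every Poisson
manifold we construct associative, continuous products $\starh$ on
$\Cinf(M)$, holomorphic in $\hbar \in \mathbb{C} \setminus (-\infty,
0]$, such that
\begin{equation}
    \label{eq:Intro}
    f \starh g \;\sim\; \sum_{r=0}^\infty \hbar^r C_r(f,g)
    \qquad (\hbar \to 0)
\end{equation}
in the $\Cinf$-topology (Theorem~\ref{theorem:Main}). No analyticity,
compactness, growth or integrality condition is needed, and $\star$ is
not replaced by an equivalent star product. The products are as close
to local as we wish. If $\star$ is Hermitian, then for $\hbar > 0$ the
complex conjugation is an involution, all classical states deform, and
there is a faithful $^*$-representation. For Wick type products on
K\"ahler manifolds the $\delta$-functionals are states up to
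corrections $O(\hbar^\infty)$ (Theorem~\ref{theorem:States}). If one
lets the involution depend on $\hbar$, as Rieffel's original
definition does, one can instead obtain a continuous field of
$C^*$-norms in which \eqref{eq:Intro} holds to all orders
(Theorem~\ref{theorem:Strict}). Finally, the singularity at $\hbar =
0$ cannot be removed: no noncommutative deformation of $\Cinf(M)$
converges, even if the $C_r$ are arbitrary continuous bilinear maps
(Theorem~\ref{theorem:NoGo}).

Summing the series \eqref{eq:Intro} by the Borel lemma gives products
which are associative only up to $O(\hbar^\infty)$. We therefore sum a
homomorphism instead of the product. In the spirit of the
Fedosov-Taylor series \cite{Fedosov}, the formal algebra embeds into
formal series of functions on $M$ with values in a convergent Wick
algebra $\Wick$. Bundles of algebras over $M$ were also used, at first
order, by Li \cite{Li}. The new step is that this embedding, although
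far from surjective, is the asymptotic expansion of
\emph{isomorphisms} $\Cinf(M) \to \Cinf(M, \Wick)$ whose inverses grow
only polynomially as $\hbar \to 0$. For this we store the missing
components in the rapidly oscillating part of a function, by an
asymptotic version of Pe\l czy\'nski's decomposition method
\cite{Pelczynski}. The $C^*$-norms rest on Tao's commutators close to
the identity \cite{Tao}. The resulting algebras are not canonical, and
they are larger than those of geometric quantization, see
Remark~\ref{remark:Scope}.

In Section~\ref{sec:Preliminary} we fix the asymptotic notions and the
Wick algebra. Section~\ref{sec:Tau} contains the formal embedding and
Section~\ref{sec:Iso} its summation by isomorphisms. The products
$\starh$ are constructed in Section~\ref{sec:Products}, where we also
discuss the point $\hbar = 0$. Section~\ref{sec:GNS} treats states and
representations, and Section~\ref{sec:Strict} the $C^*$-norms.

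\section{Preliminary results}
\label{sec:Preliminary}

Throughout, $M$ is a connected manifold of dimension $d \ge 1$ with a
fixed complete Riemannian metric. A \emph{star product} is an
associative $\mathbb{C}[[\lambda]]$-bilinear product $f \star g =
\sum_{r \ge 0} \lambda^r C_r(f,g)$ with unit $1$, where $C_0(f,g) =
fg$ and the $C_r$ are bidifferential operators. Its Poisson bracket is
given by $\I\{f,g\} = C_1(f,g) - C_1(g,f)$. It is \emph{Hermitian} if
$\cc{f \star g} = \cc{g} \star \cc{f}$, where $\cc{\lambda} =
\lambda$. We put $\Omega = \mathbb{C} \setminus (-\infty, 0]$. All
seminorms on Fr\'echet spaces are understood to be continuous.

\begin{definition}
    \label{definition:Summation}
    A summation of $\star$ consists of continuous associative products
    $\starh$ on $\Cinf(M)$ with unit $1$, for $\hbar \in \Omega$, such
    that:
    \begin{enumerate}
    \item The map $\Omega \ni \hbar \mapsto f \starh g \in \Cinf(M)$
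        is holomorphic for all $f, g$.
    \item For every $n \ge 0$ and every seminorm $q$ there is a
        seminorm $q'$ with
        \begin{equation}
            \label{eq:Summation}
            q\Big(f \starh g - \sum_{r<n} \hbar^r C_r(f,g)\Big)
            \le |\hbar|^n q'(f) q'(g)
        \end{equation}
        for all $f, g \in \Cinf(M)$ and all $\hbar \in \Omega$ with
        $|\hbar| \le 1$.
    \end{enumerate}
\end{definition}

We shall write $\hbar = \kappa^4$ and use the sets
\[
\mathbb{H} = \{\kappa \mid \RE \kappa > 0\},
\qquad
\Sigma = \{\kappa \mid 0 < |\kappa| \le 1, \; |\arg \kappa| \le \pi/4\}.
\]
On $\Sigma$ we have $\RE(1/\kappa) \ge 1/(2|\kappa|)$ and hence
\begin{equation}
    \label{eq:ExpFlat}
    |\E^{-b/\kappa}| \le n! \, (2|\kappa|/b)^n
    \qquad \textrm{for } b > 0, \; n \ge 0, \; \kappa \in \Sigma.
\end{equation}

By a \emph{family} we mean continuous linear maps $A_\kappa$, $\kappa
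\in \mathbb{H}$, between two Fr\'echet spaces such that $\kappa
\mapsto A_\kappa x$ is holomorphic for each $x$. By the
Banach-Steinhaus theorem the $A_\kappa$ are locally equicontinuous, so
compositions of families are families. Consider the estimate
\begin{equation}
    \label{eq:Order}
    q(A_\kappa x) \le |\kappa|^n q'(x)
    \qquad \textrm{for all } x \textrm{ and all } \kappa \in \Sigma.
\end{equation}
We write $A = O(\kappa^n)$ if for every $q$ it holds with some $q'$.
Borrowing a term from Colombeau's theory of generalized functions, we
call $A$ \emph{moderate} if for every $q$ it holds with some $q'$ and
some $n \in \mathbb{Z}$. For continuous linear maps $A_k$ we write $A
\sim \sum_{k \ge 0} \kappa^k A_k$ if $A - \sum_{k<n} \kappa^k A_k =
O(\kappa^n)$ for all $n$, and we call $A$ \emph{flat} if $A \sim 0$.
The same notions apply to bilinear maps. The following rules are
immediate from the definitions.

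\begin{lemma}
    \label{lemma:Rules}
    \begin{enumerate}
    \item Families with an asymptotic expansion are moderate, and
        their expansions compose as formal power series.
    \item Sums and compositions of moderate families are moderate.
    \item If $A$ is moderate and $B$ is flat, then $A \circ B$ is
        flat.
    \end{enumerate}
\end{lemma}

In the last part the order matters: we shall see in
Lemma~\ref{lemma:VP} that $B \circ A$ can be the identity.

For a Fr\'echet space $Y$ we give $\Cinf(M,Y)$ its usual Fr\'echet
topology. Let $K_\varrho$ be the closed $\varrho$-neighbourhood of a
set $K \subseteq M$. A linear map $A$ between such function spaces has
\emph{propagation} $\le \varrho$ if $\supp Af \subseteq (\supp
f)_\varrho$ for all $f$, and it is \emph{local} if this holds with
$\varrho = 0$. Propagations add under composition. A map between
spaces with continuous conjugations is \emph{real} if it intertwines
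them. A family is real if $A_\kappa$ is real for all $\kappa > 0$.

Let $s$ be the space of rapidly decreasing sequences $(x_n)_{n \ge
  1}$. We call a Fr\'echet space $Y$ with conjugation
\emph{absorbable} if there is a real isomorphism $s \to s \oplus Y$.
The shift shows that $\mathbb{C}$ is absorbable. To get more examples,
let $\mathsf{I}$ be a set with a length function $w \mapsto |w| \in
\mathbb{N}_0$ and a length preserving involution $w \mapsto w^*$.
Assume that there is exactly one element $1$ of length zero, and that
there are at most $C^\ell$ elements of length $\ell$, for some
constant $C$. We define the Fr\'echet space
\begin{equation}
    \label{eq:Lambda}
    \Lambda(\mathsf{I})
    = \Big\{ x = \sum_{w \in \mathsf{I}} x_w w \;\Big|\;
    \norm{x}_j = \sum_w |x_w| \, \E^{j|w|^2} < \infty
    \textrm{ for all } j \ge 0 \Big\}
\end{equation}
with conjugation $x^* = \sum \cc{x_w} \, w^*$.

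\begin{lemma}
    \label{lemma:Absorbable}
    We have $\Lambda(\mathsf{I}) = \mathbb{C}1 \oplus Y$, where $Y =
    \{x \mid x_1 = 0\}$ is absorbable.
\end{lemma}
\begin{proof}
    Replacing each pair $w \ne w^*$ by $w + w^*$ and $\I(w - w^*)$, we
    may assume that the basis is real. For a large integer $K$ we can
    assign distinct even numbers $n(w)$ to the elements $w \ne 1$ such
    that $K^{|w|^2} \le n(w) < K^{|w|^2+1}$. This identifies $Y$ with
    the subspace of $s$ of sequences supported on these numbers. The
    remaining indices $m_1 < m_2 < \cdots$ satisfy $k \le m_k \le 2k$,
    so the complementary subspace is isomorphic to $s$.
\end{proof}

Our first example is the Wick algebra. Let $W = \mathbb{C}[z, \cc{z}]$
be the polynomials on $\mathbb{C}^N$, with the complex conjugation as
involution and the product
\begin{equation}
    \label{eq:Wick}
    x \circ y = \sum_{\gamma \in \mathbb{N}_0^N} \frac{1}{\gamma!}
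    \frac{\partial^{|\gamma|} x}{\partial z^\gamma}
    \frac{\partial^{|\gamma|} y}{\partial \cc{z}^\gamma}.
\end{equation}
Let $W_{\le k}$ be the polynomials of degree at most $k$. By putting
$y_i = (z_i + \cc{z}_i)/\sqrt{2}$ and $\partial_i = (z_i -
\cc{z}_i)/\sqrt{2}$ we identify $W$ with the polynomial differential
operators on $\mathbb{R}^N$. The involution then becomes the formal
adjoint.

Let $\Wick = \Lambda(\mathsf{I})$, where $\mathsf{I}$ is the set of
monomials $z^\beta \cc{z}^\alpha$ and the length is the degree. The
product of two monomials of degrees $\ell$ and $\ell'$ has degree
$\ell + \ell'$, and its coefficients are non-negative with sum at most
$\E^{\ell\ell'}$. Thus $\norm{x \circ y}_j \le \norm{x}_{2j+1}
\norm{y}_{2j+1}$, and $\Wick$ is a Fr\'echet $^*$-algebra. It is a
dense subalgebra of the algebra constructed in \cite{BRW}.

\section{Construction of the formal embedding $\tau$}
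\label{sec:Tau}

We first normalize the orders of the operators $C_r$. The \emph{total
  order} of a multidifferential operator counts the derivatives on all
arguments together. The following argument is the usual computation of
the second differential Hochschild cohomology, see \cite{Vey}.

\begin{lemma}
    \label{lemma:Orders}
    There is a series $S = \id + \sum_{r \ge 1} \lambda^r S_r$ of
    differential operators with $S1 = 1$ such that the $r$-th
    coefficient of $S^{-1}(Sf \star Sg)$ has total order at most $2r$,
    for all $r$. If $\star$ is Hermitian, $S$ can be chosen real.
\end{lemma}
\begin{proof}
    Let $r \ge 1$ and assume that $C_i$ has total order $\le 2i$ for
    $i < r$. By associativity,
    \[
    f C_r(g,h) - C_r(fg,h) + C_r(f,gh) - C_r(f,g)h
    \]
    is a sum of compositions of $C_i$ and $C_{r-i}$ with $0 < i < r$,
    so it has total order $\le 2r$. In a relatively compact chart, let
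    $c(\xi,\eta)$ be the homogeneous part of degree $n > 2r$ of the
    full symbol of $C_r$ at some point. Then $c(\xi,0) = 0$ and
    \[
    c(\eta,\zeta) - c(\xi+\eta,\zeta) + c(\xi,\eta+\zeta) - c(\xi,\eta)
    = 0.
    \]
    Consider the one-form $a(\xi) = \D_\zeta c(\xi,\zeta)|_{\zeta=0}$
    on $\mathbb{R}^d$. Differentiating at $\zeta = 0$ gives $\D_\eta
    c(\xi,\eta) = a(\xi+\eta) - a(\eta)$. Hence $\D a$ is translation
    invariant. Its coefficients are homogeneous of degree $n - 2 > 0$,
    so $\D a = 0$. Thus $a = \D t$ with $t(\xi) = a(\xi)(\xi)/n$, and
    $c(\xi,\eta) = t(\xi+\eta) - t(\xi) - t(\eta)$.

    The sum of these $t$ over all $n > 2r$ is the symbol of a
    differential operator $T$ on the chart such that $T1 = 0$ and
    \[
    C_r(f,g) + f \, Tg + g \, Tf - T(fg)
    \tag{$*$}
    \]
    has total order $\le 2r$. This property is preserved when we glue
    the local operators $T$ by a partition of unity. In the Hermitian
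    case it also holds for the conjugate of $T$, and hence for its
    real part. Transforming $\star$ by $\id + \lambda^r T$ keeps the
    lower coefficients and replaces $C_r$ by ($*$). The product of
    these transformations converges $\lambda$-adically.
\end{proof}

\begin{proposition}
    \label{proposition:Tau}
    For every star product there are an $N$ and differential operators
    $\tau_k: \Cinf(M) \to \Cinf(M, W_{\le k})$, with $\tau_0 f = f 1$
    and $\tau_k 1 = 0$ for $k \ge 1$, such that the formal series
    $\tau = \sum_k \kappa^k \tau_k$ satisfies
    \begin{equation}
        \label{eq:TauHom}
        \tau(f) \circ \tau(g) = \sum_{r=0}^\infty \kappa^{4r} \tau(C_r(f,g)).
    \end{equation}
    If $\star$ is Hermitian, the $\tau_k$ can be chosen real.
\end{proposition}
\begin{proof}
    A solution for the product of Lemma~\ref{lemma:Orders}, composed
    with $S^{-1}$ at $\lambda = \kappa^4$, is a solution for $\star$.
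    So we may assume that $C_r$ has total order $\le 2r$. Let
    $\mathcal{D}$ be the algebra of series $\sum \lambda^r D_r$, where
    $D_r$ is a differential operator on $M$ of order $\le 2r$. It is
    stable under the formal adjoint $^\dagger$ for the Riemannian
    volume. The left multiplications $m(f) = f \star \cdot$ lie in
    $\mathcal{D}$ and satisfy $m(f)m(g) = m(f \star g)$.

    If $\star$ is Hermitian, we modify $m$ as follows. Integration by
    parts gives a unique $B = 1 + \lambda B_1 + \cdots \in
    \mathcal{D}$ with $\int \cc{g} \star h = \int \cc{g} \, Bh$ for
    compactly supported $g, h$. The Hermitian property and
    associativity give $B^\dagger = B$ and $m(f)^\dagger B = B \,
    m(\cc{f})$. We replace $m(f)$ by $B^{1/2} m(f) B^{-1/2}$, using
    the binomial series. Then $m(f)^\dagger = m(\cc{f})$.

    For $p \in M$ let $y \in T_pM$ be normal coordinates and let
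    $J_p(y) \, \D y$ be the Riemannian volume. Given $D \in
    \mathcal{D}$, write $J_p^{1/2} D J_p^{-1/2}$ in these coordinates
    and expand its coefficients at $y = 0$. In the resulting series
    substitute
    \[
    \lambda^r y^\alpha \partial^\beta
    \;\mapsto\;
    \kappa^{4r + |\alpha| - |\beta|} y^\alpha \partial^\beta.
    \]
    Since $|\beta| \le 2r$, the exponent is at least $2r + |\alpha|
    \ge |\alpha| + |\beta|$. We therefore obtain a power series in
    $\kappa$ whose $k$-th coefficient is a finite sum, and is a
    polynomial differential operator on $T_pM$ of degree $\le k$. Each
    step is multiplicative and preserves formal adjoints, the last one
    because it is the rescaling $y \mapsto \kappa y$, $\lambda \mapsto
    \kappa^4$.

    Finally, choose an isometric embedding of vector bundles $TM \to M
    \times \mathbb{R}^N$. The splitting $\mathbb{R}^N = T_pM \oplus
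    T_pM^\perp$ embeds the polynomial differential operators on $T_pM$
    into $W$ as a unital $^*$-subalgebra, smoothly in $p$. Let
    $\tau(f)(p)$ be the image of $m(f)$. Its coefficients depend on
    $f$ by differential operators, and it has all the stated
    properties.
\end{proof}

On a K\"ahler manifold there is a better choice. Recall that a star
product is of \emph{Wick type} if it differentiates the first argument
only in holomorphic and the second only in anti-holomorphic
directions. Let $\delta_0: \Wick \to \mathbb{C}$ be the evaluation at
$z = 0$.

\begin{proposition}
    \label{proposition:TauWick}
    For a Hermitian star product of Wick type on a K\"ahler manifold,
    one can choose a real $\tau$ as in
    Proposition~\ref{proposition:Tau} such that $\delta_0(\tau(f)(p))
    = f(p)$ for all $f$ and $p$.
\end{proposition}
\begin{proof}
    We use Fedosov's construction in the form of \cite{BW, Neumaier}.
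    It works with formal series in $\lambda$ and in fibre coordinates
    on $TM$, multiplied by the fibrewise Wick product. In unitary
    fibre coordinates this is \eqref{eq:Wick} with an extra factor
    $(2\lambda)^{|\gamma|}$. It is graded if the coordinates have
    degree $1$ and $\lambda$ has degree $2$. Every formal series of
    closed $(1,1)$-forms without constant term determines a star
    product of Wick type and a unital homomorphism from it into this
    algebra, the Fedosov-Taylor series. The homogeneous parts of this
    series are differential operators, and its restriction to the zero
    section is the identity. By \cite{Neumaier}, each star product of
    Wick type arises from exactly one series of forms. The
    construction is compatible with complex conjugation. So for
    Hermitian $\star$ the forms, and hence the Fedosov-Taylor series,
    are real.

    Embed $T^{1,0}M$ isometrically into $M \times \mathbb{C}^N$, pull
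    back by the orthogonal projection, and substitute $\lambda =
    \kappa^4$, $z \mapsto \sqrt{2} \kappa^2 z$, $\cc{z} \mapsto
    \sqrt{2} \kappa^2 \cc{z}$. This turns the fibrewise product into
    \eqref{eq:Wick} and the Fedosov-Taylor series into the required
    $\tau$.
\end{proof}

\section{Construction of the isomorphisms $L_\kappa$}
\label{sec:Iso}

This section is purely linear. We fix $\varrho > 0$ and a dense open
set $O \subseteq M$. Choose a locally finite cover of $M$ by non-empty
open sets $U_\alpha$ of diameter $\le \varrho$, each identified with
an open subset of the torus $\mathbb{T}^d = \mathbb{R}^d /
\mathbb{Z}^d$. Choose real functions $\chi_\alpha, \psi_\alpha \in
\Cinf_c(U_\alpha)$ with $\sum \chi_\alpha^2 = 1$ and $\psi_\alpha = 1$
near $\supp \chi_\alpha$. Pick distinct points $p_\alpha \in U_\alpha
\cap O$. They form a closed discrete set, so they have pairwise
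disjoint neighbourhoods $O_\alpha \subseteq U_\alpha \cap O$
diffeomorphic to $\mathbb{R}^d$.

We begin with a version of the classical Borel-Ritt theorem for
operators.

\begin{lemma}
    \label{lemma:Ritt}
    Let $A_k: \Cinf(M) \to \Cinf(M,Y)$, $k \ge 0$, be continuous local
    linear maps with $A_k 1 = 0$ for $k \ge 1$. Then there is a family
    $A \sim \sum \kappa^k A_k$ of propagation $\le \varrho$ with
    $A_\kappa 1 = A_0 1$. It is real if all $A_k$ are.
\end{lemma}
\begin{proof}
    First let $B_k: s \to Z$, $k \ge 1$, be continuous linear maps
    into a Fr\'echet space with defining seminorms $q_1 \le q_2 \le
    \cdots$. With the standard basis $e_n$ of $s$ we put
    \[
    b_{kn} = \frac{1}{k! \, (1 + q_k(B_k e_n))},
    \qquad
    B_\kappa x = \sum_{k \ge 1} \kappa^k \sum_{n \ge 1}
    \big(1 - \E^{-b_{kn}/\kappa}\big) x_n B_k e_n.
    \]
    For fixed $j$ and $k$, both $q_j(B_k e_n)$ and $1/b_{kn}$ grow at
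    most polynomially in $n$. On $\mathbb{H}$ we have $|1 -
    \E^{-b/\kappa}| \le \min(2, b/|\kappa|)$. So each inner sum
    converges, and for $k \ge j$ the seminorm $q_j$ of the $k$-th term
    is at most $|\kappa|^{k-1} \sum_n |x_n| / k!$. Thus $B$ is a
    family.

    Given $j$ and $m$, let $K = \max(j, m+1)$. On $\Sigma$, the terms
    with $k \ge K$ contribute at most $\E |\kappa|^m \sum_n |x_n|$ to
    $q_j$. In the finitely many other terms, dropping the exponentials
    causes an error of at most $|\kappa|^m q'(x)$ for some seminorm
    $q'$, by \eqref{eq:ExpFlat}. Hence $B \sim \sum_{k \ge 1} \kappa^k
    B_k$.

    Real Fourier series identify $\Cinf(\mathbb{T}^d)$ with $s$. We
    apply the above to the maps $B_k^\alpha u = \chi_\alpha^2
    A_k(\psi_\alpha u)$ on this space, and set
    \[
    A_\kappa f = A_0 f + \sum_\alpha
    B^\alpha_\kappa \big(\psi_\alpha (f - f(p_\alpha))\big).
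    \]
    The $\alpha$-th term is supported in $\supp \chi_\alpha$, depends
    only on $f|_{U_\alpha}$, and vanishes for constant $f$. In
    particular the sum is locally finite. Since $A_k$ is local and
    annihilates constants for $k \ge 1$, the $k$-th coefficient of the
    expansion is $\sum_\alpha \chi_\alpha^2 A_k f = A_k f$.
\end{proof}

The next lemma provides the room in which additional components can be
stored without affecting any asymptotic expansion.

\begin{lemma}
    \label{lemma:VP}
    There are real families $V: \Cinf(M,s) \to \Cinf(M)$ and $P:
    \Cinf(M) \to \Cinf(M,s)$ of propagation $\le \varrho$ such that
    $V$ is moderate, $P$ is flat, and
    \begin{equation}
        \label{eq:PV}
        P_\kappa V_\kappa = \id,
        \qquad
        P_\kappa 1 = 0,
        \qquad
        \supp V_\kappa u \subseteq O \textrm{ for all } u.
    \end{equation}
\end{lemma}
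\begin{proof}
    Let $1/c = \int_0^\infty \E^{-t-2/t} \, \D t$. For $\kappa \in
    \mathbb{H}$ define
    \[
    v_\kappa(t) = c \, \kappa \, \E^{-\kappa t - 1/(\kappa t)}
    \quad \textrm{for } t > 0,
    \qquad
    v_\kappa(t) = 0 \quad \textrm{for } t \le 0.
    \]
    This is a holomorphic function of $\kappa$ with values in the
    Schwartz space $\mathcal{S}(\mathbb{R})$. Since $v_\kappa(t) =
    |\kappa| v_{\kappa/|\kappa|}(|\kappa| t)$, each Schwartz seminorm
    of $v_\kappa$ grows at most like a power of $1/|\kappa|$ on
    $\Sigma$. For $Z = \Cinf(\mathbb{T}^d, s)$ consider the family
    \[
    I_\kappa: \mathcal{S}(\mathbb{R}, Z) \to Z,
    \qquad
    I_\kappa F = \int_0^\infty \E^{-1/(\kappa t)} F(t) \, \D t.
    \]
    It is flat, because \eqref{eq:ExpFlat} gives $q(I_\kappa F) \le n!
    (2|\kappa|)^n \int_0^\infty t^n q(F(t)) \, \D t$ on $\Sigma$.
    Moreover, $I_\kappa(v_\kappa \otimes u) = u$. This holds for
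    $\kappa > 0$ by the choice of $c$, and then on $\mathbb{H}$ by
    analytic continuation.

    Let $Z' \subseteq \Cinf(\mathbb{T}^d)$ be the functions of mean
    zero. Hermite and Fourier expansions show that both
    $\mathcal{S}(\mathbb{R},Z)$ and $Z'$ are isomorphic to $s$ by real
    maps. Fix a real isomorphism $\theta: \mathcal{S}(\mathbb{R},Z)
    \to Z'$.

    Choose real $\phi, \tilde{\phi} \in \Cinf_c(\mathbb{R}^d)$ with
    $\sum_{k \in \mathbb{Z}^d} \phi(\cdot + k) = 1$ and $\tilde{\phi}
    = 1$ on $\supp \phi$. Using $O_\alpha \cong \mathbb{R}^d$, define
    $\mathrm{in}_\alpha: Z' \to \Cinf_c(O_\alpha)$ by multiplying a
    periodic function by $\tilde{\phi}$. For $f \in \Cinf(M)$ let
    $\mathrm{pr}_\alpha f \in Z'$ be the periodization of $\phi
    f|_{O_\alpha}$ minus its mean. Then $\mathrm{pr}_\alpha
    \mathrm{in}_\alpha = \id$, $\mathrm{pr}_\alpha \mathrm{in}_\beta =
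    0$ for $\alpha \ne \beta$, and $\mathrm{pr}_\alpha 1 = 0$. We set
    \[
    V_\kappa u = \sum_\alpha
    \mathrm{in}_\alpha \, \theta(v_\kappa \otimes \chi_\alpha u),
    \qquad
    P_\kappa f = \sum_\alpha
    \chi_\alpha \, I_\kappa \theta^{-1} \mathrm{pr}_\alpha f.
    \]
    In both sums the $\alpha$-th term is supported in $U_\alpha$ and
    depends only on the restriction of the argument to $U_\alpha$.
    Hence the propagation is $\le \varrho$, and by local finiteness
    $V$ is moderate and $P$ is flat. Finally, $P_\kappa V_\kappa u =
    \sum_\alpha \chi_\alpha^2 u = u$.
\end{proof}

We write $\iota f = (f,0)$ for the inclusion of $\Cinf(M)$ into
$\Cinf(M) \oplus \Cinf(M,Y)$.

\begin{proposition}
    \label{proposition:Absorption}
    Let $Y$ be absorbable. Then there is a real family of isomorphisms
    \[
    \Phi^Y: \Cinf(M) \longrightarrow \Cinf(M) \oplus \Cinf(M,Y)
    \]
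    such that $\Phi^Y - \iota$ is flat and the inverses form a
    moderate family. Both have propagation $\le 2\varrho$. Moreover,
    $\Phi^Y_\kappa 1 = (1,0)$, and the first component of
    $\Phi^Y_\kappa f$ equals $f$ on $M \setminus O$.
\end{proposition}
\begin{proof}
    Let $\sigma = (\sigma_1, \sigma_2): s \to s \oplus Y$ be a real
    isomorphism, acting pointwise on $\Cinf(M,s)$. Put
    \begin{align*}
        \Phi^Y f &= \big(f - VPf + V\sigma_1 Pf, \; \sigma_2 Pf\big), \\
        \Psi(g,y) &= g - VPg + V\sigma^{-1}(Pg, y).
    \end{align*}
    Since $PV = \id$, every $f$ is uniquely the sum of $f - VPf \in
    \ker P$ and $VPf$. Both maps keep the part in $\ker P$, and they
    act on the other part by $\sigma$ and $\sigma^{-1}$, respectively.
    So they are inverse to each other. The remaining claims follow
    from Lemma~\ref{lemma:Rules} and Lemma~\ref{lemma:VP}.
\end{proof}

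We can now sum any formal deformation of $\iota$ by isomorphisms.

\begin{theorem}
    \label{theorem:Iso}
    Let $Y$ be absorbable and let $\tau_k: \Cinf(M) \to \Cinf(M)
    \oplus \Cinf(M,Y)$ be continuous local linear maps with $\tau_0 =
    \iota$ and $\tau_k 1 = 0$ for $k \ge 1$. Then there is a family
    $L$ of isomorphisms between these two spaces with the following
    properties:
    \begin{enumerate}
    \item $L \sim \sum \kappa^k \tau_k$, and $L^{-1}$ is a moderate
        family.
    \item $L_\kappa 1 = (1,0)$, and $L_\kappa^{\pm 1}$ has propagation
        $\le 9\varrho$.
    \item $L$ is real if all $\tau_k$ are.
    \item If the first component of $\tau_k$ vanishes for all $k \ge
        1$, then the first component of $L_\kappa f$ equals $f$ on $M
        \setminus O$.
    \end{enumerate}
\end{theorem}
\begin{proof}
    Write $\sum \kappa^k \tau_k = (T, T')$. The series $T = \id +
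    \cdots$ is formally invertible. Lemma~\ref{lemma:Ritt} gives
    families $A \sim T$, $A' \sim T^{-1}$ and $A'' \sim T'T^{-1}$ with
    $A1 = A'1 = 1$ and $A''1 = 0$.

    The maps $A_\kappa$ need not be invertible. As in Whitehead's
    lemma in algebraic $K$-theory, we pass to $\Cinf(M) \oplus
    \Cinf(M)$ and define
    \[
    G(f,g) = \big(g + Af, \; f - A'(g + Af)\big).
    \]
    This is the flip followed by two shears. Hence $G_\kappa$ is
    invertible for every $\kappa$, and $G^{\pm 1}$ are families with
    asymptotic expansions and propagation $\le 2\varrho$. We have
    $G\iota \sim \iota T$ and $G(1,0) = (1,0)$. With $\Phi =
    \Phi^{\mathbb{C}}$ put
    \[
    \widetilde{A} = \Phi^{-1} G \, \Phi.
    \]
    This is a family of automorphisms of the space $\Cinf(M)$ which
    fixes $1$ and has a moderate inverse. Both $G\Phi$ and $\Phi A$
    have the expansion $\iota T$. Therefore $\widetilde{A} - A =
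    \Phi^{-1}(G\Phi - \Phi A)$ is flat by Lemma~\ref{lemma:Rules}, and
    $\widetilde{A} \sim T$. If $T = \id$ we simply take $\widetilde{A}
    = \id$.

    Now let $G'(f,y) = (f, y + A''f)$ and
    \[
    L = G' \, \Phi^Y \widetilde{A}.
    \]
    All three factors have moderate inverses, and $L \sim (T,
    T'T^{-1}T) = (T,T')$. The other properties follow from those of
    the factors.
\end{proof}

\section{The products $\starh$}
\label{sec:Products}

It remains to pull back the fibrewise product by $L_\kappa$. For use
in Section~\ref{sec:Strict} we allow this product to depend on
$\kappa$. Let $\Lambda = \Lambda(\mathsf{I})$ be as in
\eqref{eq:Lambda}. Let $\mu$ be a family of associative products on
$\Lambda$ with unit $1$ such that $\mu - \mu_0$ is flat for some
continuous product $\mu_0$. Assume we are given a unital homomorphism
$W \to (\Lambda, \mu_0)$. Through it we regard the series $\tau$ of
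Proposition~\ref{proposition:Tau} as having values in
$\Cinf(M,\Lambda) = \Cinf(M) \oplus \Cinf(M,Y)$. By
Lemma~\ref{lemma:Absorbable} we can apply Theorem~\ref{theorem:Iso}
and obtain isomorphisms $L_\kappa: \Cinf(M) \to \Cinf(M,\Lambda)$.

\begin{proposition}
    \label{proposition:Pullback}
    For $\hbar \in \Omega$ let $\kappa = \hbar^{1/4}$ be the principal
    root. Then
    \begin{equation}
        \label{eq:Product}
        f \starh g = L_\kappa^{-1} \mu_\kappa(L_\kappa f, L_\kappa g),
    \end{equation}
    with $\mu_\kappa$ applied pointwise on $M$, is a summation of
    $\star$. The support of $f \starh g$ is contained in $(\supp
    f)_{18\varrho} \cap (\supp g)_{18\varrho}$.
\end{proposition}
\begin{proof}
    By the Leibniz rule, $\mu$ induces a family of products on
    $\Cinf(M,\Lambda)$ for which $\mu - \mu_0$ is again flat. Thus
    \eqref{eq:Product} is associative, continuous and holomorphic in
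    $\hbar$. The claims on the unit and on supports follow from
    Theorem~\ref{theorem:Iso}, Part~\textit{ii.)}.

    To prove \eqref{eq:Summation}, consider the bilinear family
    \[
    R^{(m)}_\kappa(f,g) = \mu_\kappa(L_\kappa f, L_\kappa g)
    - L_\kappa \sum_{r<m} \kappa^{4r} C_r(f,g).
    \]
    It has an asymptotic expansion, and by \eqref{eq:TauHom} the
    coefficients of order less than $4m$ vanish. So $R^{(m)} =
    O(\kappa^{4m})$. Let a seminorm $q$ and $n \ge 0$ be given. Since
    $L^{-1}$ is moderate, there are $a \ge 0$ and $q_1$ with
    $q(L_\kappa^{-1} x) \le |\kappa|^{-a} q_1(x)$ on $\Sigma$. These
    do not depend on $m$, so we can choose $m$ with $4m - a \ge 4n$.
    Then
    \[
    q\Big(f \starh g - \sum_{r<m} \hbar^r C_r(f,g)\Big)
    \le |\kappa|^{-a} q_1\big(R^{(m)}_\kappa(f,g)\big)
    \le |\hbar|^n q_2(f) q_2(g)
    \]
    for some seminorm $q_2$ and $|\hbar| \le 1$. The finitely many
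    terms $\hbar^r C_r(f,g)$ with $n \le r < m$ satisfy an estimate of
    the same kind.
\end{proof}

Taking $\Lambda = \Wick$ with the constant product $\mu_\kappa =
\circ$ gives the main result.

\begin{theorem}
    \label{theorem:Main}
    Let $\star$ be a star product on $M$ and let $r_0 > 0$. Then
    $\star$ has a summation with the following properties:
    \begin{enumerate}
    \item For every $\hbar \in \Omega$ the Fr\'echet algebra
        $(\Cinf(M), \starh)$ is isomorphic to $\Cinf(M, \Wick)$.
    \item $\supp(f \starh g) \subseteq (\supp f)_{r_0} \cap (\supp
        g)_{r_0}$. In particular, $\Cinf_c(M)$ is a two-sided ideal.
    \item If $\star$ is Hermitian and $\hbar > 0$, then $\cc{f \starh
          g} = \cc{g} \starh \cc{f}$, and the isomorphism in the first
        part is a $^*$-isomorphism.
    \end{enumerate}
\end{theorem}
\begin{proof}
    Apply Proposition~\ref{proposition:Pullback} with $\varrho =
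    r_0/18$. The metric is complete, so $K_{r_0}$ is compact for
    compact $K$. In the Hermitian case $\tau$, and hence $L$, is real.
\end{proof}

\begin{corollary}
    \label{corollary:Smooth}
    Every star product is the Taylor series at $\hbar = 0$ of
    associative products $\starh$ on $\Cinf(M)$, $\hbar \in
    \mathbb{R}$, such that $(\hbar, f, g) \mapsto f \starh g$ is
    smooth.
\end{corollary}
\begin{proof}
    Apply the Cauchy estimates to \eqref{eq:Summation} on the disks of
    radius $\hbar/2$ around small $\hbar > 0$. They show that
    \eqref{eq:Intro} can be differentiated term by term, with
    remainder estimates of the same form. For $\hbar < 0$ use a
    summation of the star product $\sum (-\lambda)^r C_r$, evaluated
    at $-\hbar$. All derivatives then match at $\hbar = 0$.
\end{proof}

By Kontsevich's existence theorem \cite{Kontsevich}, every Poisson
manifold thus has a smooth deformation of its full algebra $\Cinf(M)$
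in the direction of the bracket. In particular, every Poisson
structure on $\mathbb{R}^d$, polynomial or not, has a strict
deformation quantization in the Fr\'echet sense of \cite{BS}.

For bidifferential $C_r$ it is well known that \eqref{eq:Intro}
diverges for suitable smooth $f$ and $g$, because their jets can be
prescribed freely. This argument says nothing about non-local
cochains. Since the products above are non-local, one might hope to
remove the singularity at $\hbar = 0$ by a non-local equivalence. The
next theorem excludes this.

\begin{theorem}
    \label{theorem:NoGo}
    Let $\star = \sum \lambda^r C_r$ be an associative formal
    deformation of the pointwise product on $\Cinf(M)$ by arbitrary
    continuous bilinear maps $C_r$. Assume that $\sum_r q(C_r(f,g))
    t^r$ has a positive radius of convergence for all $f$, $g$ and
    every seminorm $q$. Then $\star$ is commutative.
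\end{theorem}
\begin{proof}
    Fix $q$. The closed sets $\{(f,g) \mid q(C_r(f,g)) \le j^{r+1}
    \textrm{ for all } r\}$, $j \in \mathbb{N}$, cover $\Cinf(M)
    \times \Cinf(M)$. By Baire's theorem one of them has an interior
    point. By bilinearity there is then \emph{one} seminorm $q'$ with
    \[
    q(C_r(f,g)) \le 4 j^{r+1} q'(f) q'(g)
    \qquad \textrm{for all } r, f, g.
    \tag{$*$}
    \]

    Suppose that $\star$ is not commutative, and let $k$ be minimal
    such that $C_k$ is not symmetric. For each $f$ we have $[f,
    \cdot]_\star = \lambda^k Z_f + \cdots$. Here $Z_f$ is a derivation
    of the pointwise product, that is, a complex vector field. Choose
    $f$ and $p$ with $Z_f(p) \ne 0$. Then $Z_f^n g$ is the coefficient
    of $\lambda^{kn}$ in
    \[
    ([f, \cdot]_\star)^n g
    = \sum_{i=0}^n (-1)^i \binom{n}{i}
    \big(f^{\star(n-i)} \star g\big) \star f^{\star i},
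    \]
    where empty powers are omitted. However large $n$ is, $g$ takes
    part in at most two multiplications. So $Z_f^n g$ is a finite sum
    of terms $C_r(C_{r'}(a,g),b)$, $C_r(a,g)$ and $C_r(g,b)$, with $a$
    and $b$ independent of $g$.

    Apply ($*$) to $q(h) = |h(p)|$ and then to the resulting $q'$. We
    obtain a seminorm $q''$, independent of $n$, and constants $c_n$
    with $|(Z_f^n g)(p)| \le c_n q''(g)$. But $q''$ involves only
    finitely many derivatives, while the distribution $g \mapsto
    (Z_f^n g)(p)$ has order exactly $n$. This is a contradiction for
    large $n$.
\end{proof}

\begin{corollary}
    \label{corollary:NoGo}
    Let $\starh$ be continuous associative products on $\Cinf(M)$
    which depend holomorphically on $\hbar$ in a disk around $0$, and
    let $\star_0$ be the pointwise product. Then all $\starh$ are
    commutative.
\end{corollary}
\begin{proof}
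    By the Banach-Steinhaus theorem and the Cauchy estimates, the
    Taylor series at $0$ satisfies the assumptions of
    Theorem~\ref{theorem:NoGo}.
\end{proof}

\section{Positive functionals and coherent states}
\label{sec:GNS}

Let $\star$ be Hermitian and let $\starh$ be the summation of
Theorem~\ref{theorem:Main}. For $p \in M$ and $\hbar = \kappa^4 > 0$
we define
\begin{equation}
    \label{eq:State}
    \omega_{p,\hbar}(f) = \delta_0\big((L_\kappa f)(p)\big).
\end{equation}
These functionals take over the role which the $\delta$-functionals
play in \cite{BRW}. The second part below is a non-formal counterpart
of the deformation of classical states in \cite{BuW}.

\begin{theorem}
    \label{theorem:States}
    \begin{enumerate}
    \item Each $\omega_{p,\hbar}$ is a continuous state of $(\Cinf(M),
        \starh)$. Its GNS representation acts on a dense subspace of
        the Bargmann-Fock space over $\mathbb{C}^N$. For fixed
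        $\hbar$, the direct sum of these representations over $p \in
        M$ is faithful.
    \item For every compactly supported probability measure $\nu$, the
        states $\int \omega_{p,\hbar} \, \D\nu(p)$ depend
        real-analytically on $\hbar > 0$ and converge to $\nu$ as
        $\hbar \to 0$.
    \item Let $M$ be K\"ahler, let $\star$ be of Wick type, and let $O
        \subseteq M$ be open and dense. Then the summation can be
        chosen such that
        \begin{equation}
            \label{eq:DeltaFlat}
            \omega_{p,\hbar}(f) = f(p) + O(\hbar^\infty)
        \end{equation}
        for all $f$, locally uniformly in $p \in M$, and such that
        $\omega_{p,\hbar} = \delta_p$ for all $p \notin O$ and all
        $\hbar > 0$.
    \end{enumerate}
\end{theorem}
\begin{proof}
    For $x = \sum x_{\beta\alpha} z^\beta \cc{z}^\alpha \in \Wick$,
    formula \eqref{eq:Wick} gives $\delta_0(\cc{x} \circ x) =
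    \sum_\alpha \alpha! \, |x_{0\alpha}|^2$. So $\delta_0$ is a state.
    As in \cite[Sect.~6]{BRW}, its GNS space consists of the
    anti-holomorphic elements of $\Wick$ with the Bargmann-Fock inner
    product, and $x$ acts by
    \[
    \pi(x) = \sum_{\alpha,\beta} x_{\beta\alpha} \, \cc{z}^\alpha
    \frac{\partial^{|\beta|}}{\partial \cc{z}^\beta}.
    \]
    If $x \ne 0$, take $\beta$ of minimal length such that some
    $x_{\beta\alpha} \ne 0$. Then $\pi(x) \cc{z}^\beta = \beta!
    \sum_\alpha x_{\beta\alpha} \cc{z}^\alpha \ne 0$, so $\pi$ is
    faithful. The maps $f \mapsto (L_\kappa f)(p)$ are continuous
    unital $^*$-homomorphisms onto $\Wick$, and their kernels have
    trivial intersection. This proves the first part.

    The second part holds because $L$ is holomorphic and $L - \iota =
    O(\kappa)$.

    For the third part we use the series $\tau$ of
    Proposition~\ref{proposition:TauWick}, whose first component is
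    the identity. The function $p \mapsto \omega_{p,\hbar}(f)$ is the
    first component of $L_\kappa f$. So both claims follow from
    Theorem~\ref{theorem:Iso}, Parts~\textit{i.)} and \textit{iv.)}.
\end{proof}

Note that $O$ can have arbitrarily small volume. We do not know
whether all $\delta$-functionals can be made exactly positive at the
same time.

\section{Strict deformation quantization to all orders}
\label{sec:Strict}

The algebra $\Wick$ has no $C^*$-norm, since by the Wintner-Wielandt
theorem the identity is not a commutator of bounded operators.
However, Proposition~\ref{proposition:Pullback} needs the canonical
commutation relations only up to a flat error. We shall use the
following result of Tao, which is the main theorem of \cite{Tao}.
There are constants $C$ and $c$ such that for every $0 < \eta \le 1/2$
there are bounded operators $D$, $X$ on $\ell^2$ with
\begin{equation}
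    \label{eq:Tao}
    \norm{[D,X] - 1} \le \eta
    \qquad \textrm{and} \qquad
    \norm{D} \norm{X} \le C \log^c(1/\eta).
\end{equation}
The value of $c$ plays no role for us.

For $\varepsilon \in \mathbb{C}$ let $F_\varepsilon$ be the unital
algebra with generators $X$, $D$, $U$, $X^*$, $D^*$, $U^*$ and
relations
\begin{equation}
    \label{eq:SoftRelations}
    DX = XD + 1 + \varepsilon U,
    \qquad
    X^*D^* = D^*X^* + 1 + \varepsilon U^*.
\end{equation}
We read these as rewriting rules from left to right. Each application
lowers the number of pairs of positions in a word with a $D$ to the
left of an $X$, or an $X^*$ to the left of a $D^*$. The two left hand
sides do not overlap. By the diamond lemma \cite{Bergman}, the
\emph{reduced} words, those containing neither $DX$ nor $X^*D^*$, form
a basis of $F_\varepsilon$. A word of length $\ell$ has at most
$\ell^2$ such pairs. So it is a combination of reduced words of length
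$\le \ell$, with coefficients polynomial in $\varepsilon$ whose
absolute values have sum at most $(2 + |\varepsilon|)^{\ell^2}$.

Let $\Soft = \Lambda(\mathsf{I})$, where $\mathsf{I}$ is the set of
$N$-tuples of reduced words, with the total length and the obvious
involution. By the above, the product of $F_\varepsilon^{\otimes N}$
extends to a product $\mu^\varepsilon$ on $\Soft$ with
\begin{equation}
    \label{eq:SoftEstimate}
    \norm{\mu^\varepsilon(x,y)}_j \le \norm{x}_{j'} \norm{y}_{j'}
    \qquad \textrm{for } j' \ge 2j + 2\log(2 + |\varepsilon|).
\end{equation}
It is entire in $\varepsilon$, and for real $\varepsilon$ it makes
$\Soft$ a $^*$-algebra. We put
\[
\varepsilon(\kappa) = \E^{-(\log \kappa)^2},
\qquad
\mu_\kappa = \mu^{\varepsilon(\kappa)},
\qquad
\mu_0 = \mu^0.
\]
On $\Sigma$ the function $\varepsilon(\kappa)$ is bounded and decays
faster than every power of $|\kappa|$. By \eqref{eq:SoftEstimate} and
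the Schwarz lemma, $\mu - \mu_0$ is flat. Sending $y_i$ and
$\partial_i$ to the elements $X$ and $D$ of the $i$-th tensor factor
defines a unital homomorphism $W \to (\Soft, \mu_0)$. Hence
Proposition~\ref{proposition:Pullback} applies.

Let $\mathfrak{H} = \ell^2 \otimes \ell^2$ and $\kappa > 0$. Any
bounded operators $X_i$, $D_i$ on $\mathfrak{H}$, $i = 1, \ldots, N$,
define a continuous unital $^*$-representation of $(\Soft,
\mu_\kappa)$ on $\mathfrak{H}^{\otimes N}$. In it the generators $X$,
$D$, $U$ of the $i$-th factor act on the $i$-th copy of $\mathfrak{H}$
by $X_i$, $D_i$ and $([D_i,X_i] - 1)/\varepsilon(\kappa)$.

\begin{lemma}
    \label{lemma:SoftReps}
    There are unital $^*$-representations $\pi_{\kappa,a}$ of $(\Soft,
    \mu_\kappa)$ on $\mathfrak{H}^{\otimes N}$, for $\kappa > 0$ and
    $a$ in an index set independent of $\kappa$, with the following
    properties:
    \begin{enumerate}
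    \item $\norm{\pi_{\kappa,a}(x)} \le K(\kappa) \norm{x}_1$, where
        $K$ is continuous and $K(\kappa) = O(\kappa^{-1/2})$ as
        $\kappa \to 0$.
    \item The operator $\pi_{\kappa,a}(x)$ is norm continuous in
        $\kappa > 0$, uniformly in $a$ and in $\norm{x}_1 \le 1$.
    \item For fixed $\kappa$, if $\pi_{\kappa,a}(x) = 0$ for all $a$,
        then $x = 0$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    For $n \ge 1$ take $D^{(n)}$, $X^{(n)}$ as in \eqref{eq:Tao} with
    $\eta = \E^{-n}$, rescaled to have equal norms. Let them act on
    the first factor of $\mathfrak{H}$ for even $n$ and on the second
    for odd $n$. Put $t = 2 + (\log \kappa)^2$, so that $\varepsilon =
    \varepsilon(\kappa) = \E^{2-t}$. For $n \le t \le n+1$ and
    $\vartheta = \frac{\pi}{2}(t-n)$ let
    \[
    X_\kappa = \cos\vartheta \, X^{(n)} + \sin\vartheta \, X^{(n+1)},
    \qquad
    D_\kappa = \cos\vartheta \, D^{(n)} + \sin\vartheta \, D^{(n+1)}.
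    \]
    These operators are norm continuous in $\kappa$. The mixed
    commutators vanish, so
    \[
    \norm{[D_\kappa, X_\kappa] - 1} \le \E^{-n} \le \varepsilon/\E.
    \]
    Their norms are at most $R = 1 + 2\sqrt{C(t+1)^c}$.

    Let $a = (a_i, a_i')_{i \le N}$ run through all tuples of
    contractions on $\mathfrak{H}$. Let $\pi_{\kappa,a}$ be the
    representation defined by
    \[
    X_i = X_\kappa + \frac{\varepsilon}{12R} \, a_i,
    \qquad
    D_i = D_\kappa + \frac{\varepsilon}{12R} \, a_i'.
    \]
    The perturbation changes the commutator by at most
    $\varepsilon/2$. So $U$ acts by a contraction, and all generators
    act with norm $\le 2R$. Since $(2R)^\ell \E^{-\ell^2} \le
    \E^{(\log 2R)^2/4}$, the first part holds with $K(\kappa) =
    \E^{(\log 2R)^2/4}$. Indeed, $R$ grows only like a power of
    $\log(1/\kappa)$ as $\kappa \to 0$.

    The second part is clear for each basis vector. It follows in
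    general because $(2R)^\ell \E^{-\ell^2} \to 0$ as $\ell \to
    \infty$, locally uniformly in $\kappa$.

    For the third part, eliminate $U$ and $U^*$ from $x$ by means of
    \eqref{eq:SoftRelations}. A basis vector of length $\ell$ becomes
    a combination of tuples of words in $X$, $D$, $X^*$, $D^*$ of
    length $\le 2\ell$. The absolute values of its coefficients have
    sum at most $(3/\varepsilon)^\ell$. Thus $x = \sum_v y_v v$ in
    $(\Soft, \mu_\kappa)$, where $v$ runs through all $N$-tuples of
    words in these four letters and $\sum_v |y_v| \E^{j|v|^2} <
    \infty$ for all $j$.

    Evaluate this series on arbitrary bounded operators $(X_i, D_i)$
    and their adjoints. The result is real-analytic along every real
    line in $B(\mathfrak{H})^{2N}$. By assumption it vanishes on an
    open set, so it vanishes everywhere. By scaling, each homogeneous
    polynomial $\sum_{|v| = \ell} y_v v$ vanishes on all tuples $(X_i,
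    D_i, X_i^*, D_i^*)$. These tuples form a real form of the complex
    vector space $B(\mathfrak{H})^{4N}$. So the polynomial vanishes
    even if the four letters in each factor are replaced by
    independent operators. Identify $\mathfrak{H}$ with the
    $\ell^2$-space of the free monoid on four letters and take the
    four left shifts. Applied to the tuple of empty words, the $v$
    give orthonormal vectors. Hence all $y_v$ vanish and $x = 0$.
\end{proof}

\begin{theorem}
    \label{theorem:Strict}
    Every star product on $M$ has a summation $\starh$ for which
    $\Cinf_c(M)$ is an ideal carrying, for each $\hbar > 0$, an
    involution $*_\hbar$ and a $C^*$-norm $\norm{\cdot}_\hbar$.
    Together with the pointwise product, the complex conjugation and
    the supremum norm at $\hbar = 0$, they have the following
    properties:
    \begin{enumerate}
    \item Let $f_1, \ldots, f_k \in \Cinf_c(M)$ and let $Q$ be a
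        noncommutative $^*$-polynomial without constant term,
        evaluated with $\starh$ and $*_\hbar$. Then $\hbar \mapsto
        \norm{Q(f_1, \ldots, f_k)}_\hbar$ is continuous on
        $[0,\infty)$. In particular, $\norm{f}_\hbar \to
        \norm{f}_\infty$ and $\|f^{*_\hbar} - \cc{f}\|_\hbar \to 0$ as
        $\hbar \to 0$.
    \item For all $f, g \in \Cinf_c(M)$ and all $n \ge 0$ we have
        \begin{equation}
            \label{eq:AllOrders}
            \Big\| f \starh g - \sum_{r<n} \hbar^r C_r(f,g) \Big\|_\hbar
            = O(\hbar^n)
            \qquad (\hbar \to 0).
        \end{equation}
    \end{enumerate}
\end{theorem}
\begin{proof}
    Take the summation \eqref{eq:Product} with $\Lambda = \Soft$.
    Since $L_\kappa^{\pm 1}$ has bounded propagation, $L_\kappa$ maps
    $\Cinf_c(M)$ onto $\Cinf_c(M, \Soft)$. For $\hbar = \kappa^4 > 0$
    define
    \[
    f^{*_\hbar} = L_\kappa^{-1}\big((L_\kappa f)^*\big),
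    \qquad
    \norm{f}_\hbar = \sup_{p, a}
    \norm{\pi_{\kappa,a}\big((L_\kappa f)(p)\big)}.
    \]
    By Lemma~\ref{lemma:SoftReps} this is a finite and definite
    $C^*$-norm.

    Let $M_0 \subseteq M$ be compact. If $\supp f \subseteq M_0$, then
    $L_\kappa f$ is supported in a compact set independent of $f$ and
    $\kappa$. From $L - \iota = O(\kappa)$ and the first part of the
    lemma we get a seminorm $q$ with
    \[
    \sup_{p,a}
    \norm{\pi_{\kappa,a}\big((L_\kappa f)(p)\big) - f(p) 1}
    \le \kappa^{1/2} q(f)
    \tag{$*$}
    \]
    for all such $f$ and $0 < \kappa \le 1$. Together with the second
    part of the lemma, this shows that $\pi_{\kappa,a}((L_\kappa
    f)(p))$ is norm continuous in $\kappa \in [0,\infty)$, uniformly
    in $p$ and $a$, if we give it the value $f(p)1$ at $\kappa = 0$.
    The same then holds for $^*$-polynomials in such operators, which
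    proves the first part.

    By ($*$) we also have $\norm{f}_\hbar \le \norm{f}_\infty + q(f)$
    for $\supp f \subseteq M_0$ and $\hbar \le 1$. The function in
    \eqref{eq:AllOrders} is supported in a compact set independent of
    $\hbar$. So the second part follows from \eqref{eq:Summation}.
\end{proof}

Negative values of $\hbar$ are added as in
Corollary~\ref{corollary:Smooth}. The case $n = 2$ of
\eqref{eq:AllOrders} gives Dirac's condition for the bracket of
$\star$. Thus every star product is the full asymptotic expansion of a
strict deformation quantization of $\Cinf_c(M)$ in the sense of
\cite[Def.~1.1]{Rieffel89}. That definition allows the involution to
depend on $\hbar$. Several later definitions require it to be the
complex conjugation, and we make no claim about those.

\begin{corollary}
    \label{corollary:NotUnique}
    Every star product has two summations whose algebras are
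    non-isomorphic for every $\hbar > 0$.
\end{corollary}
\begin{proof}
    The algebra of Theorem~\ref{theorem:Main} contains two elements
    with commutator $1$. The algebra $(\Cinf(M), \starh)$ of
    Theorem~\ref{theorem:Strict} has a unital representation by
    bounded operators, so it contains no such pair.
\end{proof}

\begin{remark}
    \label{remark:Scope}
    In both constructions the isomorphism class of the algebra at a
    fixed $\hbar \ne 0$ does not depend on $\star$, once $N$ is fixed,
    and its centre contains a copy of $\Cinf(M)$. The star product
    enters through $L_\kappa$, which specifies the quantum observable
    belonging to each classical one. We do not claim that these
    algebras reproduce the spectra of Berezin-Toeplitz operators or
    respect symmetries of $\star$. Theorem~\ref{theorem:Main} and
    Corollary~\ref{corollary:NotUnique} show that a formal star
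    product can always be realized by Fr\'echet algebras, but never
    determines them. A general theorem recovering a particular strict
    quantization from its asymptotics, as asked for in \cite{BRW},
    must therefore impose further conditions.
\end{remark}

\end{document}
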